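\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Contact Anosov flows, resonant states and marked length spectrum rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every time-preserving topological conjugacy between contact Anosov flows is smooth. Hence the marked length spectrum of a closed negatively curved manifold determines its volume and its Pollicott-Ruelle resonances and resonant states on forms of every degree. We then prove the Burns-Katok conjecture, that the marked length spectrum determines the metric, whenever one of the two metrics is sufficiently pinched. In dimension three $1/3$-pinching suffices. In higher dimensions the pinching constant is independent of the manifold and of the dimension.
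\end{abstract}
\maketitle

\section*{Introduction}
Pollicott-Ruelle resonances are defined by means of the smooth structure of a flow, and yet some of them carry topological information. For geodesic flows, the multiplicity of the resonance zero on perpendicular one-forms is the first Betti number on negatively curved surfaces \cite{DZ17} and near hyperbolic metrics in dimensions other than three \cite{KW20}. In dimension three it depends on the metric \cite{CDDP22}. This leads to two questions. Does the geodesic flow, regarded as a topological flow, determine the resonances? Does it determine the metric? The topological flow is encoded by the \emph{marked length spectrum}, which assigns to each free homotopy class the length of its closed geodesic. A positive answer to the second question is the conjecture of Burns and Katok \cite{BK85}. We recall three groups of results.

Otal \cite{Ota90} and Croke \cite{Cro90} proved the conjecture for surfaces; see \cite{GLP25} for Anosov surfaces. In higher dimensions Katok \cite{Kat88} treated conformal metrics. Hamenst\"adt \cite{Ham99}, using \cite{BCG95}, treated the case in which one metric is locally symmetric, and Butt \cite{But25} made her theorem quantitative.

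A second group of results is local. Using the resolvent of the flow, Guillarmou and Lefeuvre \cite{GL19} proved the conjecture for two metrics that are close to each other in a high $C^k$ norm. Local results for unmarked lengths were obtained recently in \cite{DDMO26,Hum26}.

The third group concerns the regularity of the conjugacy between the flows. Feldman and Ornstein \cite{FO87} showed that a conjugacy between three-dimensional contact Anosov flows is $C^1$. Gogolev and Rodriguez Hertz \cite{GRH} extended this to higher dimensions when the stable and unstable bundles are $C^1$. Hamenst\"adt's proof \cite{Ham99} that the marked length spectrum determines the volume also needs a $C^1$ splitting for one of the metrics. In general these bundles are only H\"older continuous.

Our first step removes all such assumptions. Throughout, manifolds, metrics and contact forms are $C^\infty$, and closed manifolds are connected.

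\begin{thm}\label{thm:smooth}
Let $\varphi^1_t,\varphi^2_t$ be Anosov Reeb flows on closed contact manifolds $(\N_1,\alpha_1)$, $(\N_2,\alpha_2)$. Every homeomorphism $\Phi:\N_1\to\N_2$ with $\Phi\circ\varphi_t^1=\varphi^2_t\circ\Phi$ for all $t$ is a $C^\infty$ diffeomorphism, and $\Phi^*\alpha_2=\alpha_1$.
\end{thm}

This answers the first question (see Section \ref{sec:prelim} for the notation).

\begin{prop}\label{prop:res}
Two closed negatively curved manifolds with the same marked length spectrum have smoothly conjugate geodesic flows and equal volumes. For all $p$ and all $\lambda\in\C$ the conjugacy induces an isomorphism
\[
\Res_{\mathcal L_{X_2},\Lambda^pX_2^\perp}(\lambda)\cong\Res_{\mathcal L_{X_1},\Lambda^pX_1^\perp}(\lambda)
\]
that intertwines the Lie derivatives.
\end{prop}

In the second step we differentiate the conjugacy along the unit spheres and obtain our main result.

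\begin{thm}\label{thm:main}
There is an absolute constant $\eps_0>0$ with the following property. Let $(\M_1,g_1)$, $(\M_2,g_2)$ be closed negatively curved manifolds of dimension $n+1\geq3$ with the same marked length spectrum. Suppose that the sectional curvature $K$ of $g_2$ satisfies one of the conditions
\begin{enumerate}
\item $-3\leq K\leq-1$ and $n+1=3$,
\item $-1-\eps_0\leq K\leq-1$.
\end{enumerate}
Then the marking is induced by an isometry.
\end{thm}

\begin{rem}
The metric $g_1$ need not be pinched or close to $g_2$. No bound on the diameter, the injectivity radius or the derivatives of the curvature is involved. Thus (2) applies to sufficiently pinched Gromov-Thurston manifolds \cite{GT87}, which carry no hyperbolic metric. We do not compute $\eps_0$, and we do not prove the Burns-Katok conjecture without pinching. For the related boundary rigidity problem near the hyperbolic metric see \cite{BI13}.
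\end{rem}

The proof of Theorem \ref{thm:smooth} in Section \ref{sec:smooth} has three steps.
\begin{enumerate}
\item The conjugacy preserves the time gap between an unstable and a stable leaf. We let the stable leaf approach that of a periodic point and expand the gap asymptotically. This gives smooth equations between the jets of corresponding unstable leaves.
\item The jets depend only continuously on the leaf, but Sard's theorem still gives enough directions in which to differentiate the equations. It follows that at one point $\Phi$ agrees to high order, along the unstable leaf, with a smooth map.
\item An a priori estimate spreads this regularity over the manifold.
\end{enumerate}
Differentiating the time gap to obtain functions matched by $\Phi$ is the idea of \cite{GRH}. Length asymptotics near a periodic orbit are used for billiards in \cite{BDKL20}. Step (3) is related to the bootstrap of regularity in \cite{dlL92}.

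The proof of Theorem \ref{thm:main} in Section \ref{sec:pinched} goes as follows.
\begin{enumerate}
\item The conjugacy maps each unit sphere of $g_1$ to a wave front for $g_2$ that is invariant under reversal of the normal. A Riccati equation shows that a certain volume of these fronts is, on average, at least the volume of a round sphere.
\item In dimension three the Gauss-Bonnet formula and a Morse-theoretic count give the opposite inequality for each front.
\item In general it follows from a Crofton inequality in de Sitter space and Fathi's transport inequality \cite{Fat18}. Equality forces each front to be a point.
\end{enumerate}
Comparing an inequality along the flow with an integral over the images of the fibers is the scheme of the two-dimensional proofs \cite{Cro90,Ota90}; see also \cite{CK94}. In Euclidean space our fronts are the projective hedgehogs of \cite{MM97}. The Crofton argument is modelled on \cite{ST05}, and the bound on the size of the fronts is akin to \cite{Bis15}.

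\section{Contact Anosov flows and geodesic flows}\label{sec:prelim}
\subsection{Invariant foliations and resonances on forms}
Let $\alpha$ be a contact form on a closed manifold $\N^{2n+1}$ whose Reeb field $X$ generates an Anosov flow $\varphi_t$. Then $\ker\alpha=E^s\oplus E^u$, and the strong stable and unstable leaves $W^s(q)$, $W^u(q)$ are Legendrian. The local leaves are smooth and depend continuously on $q$ in the $C^\infty$ topology. We write $W^u_\rho(q)$ for the open disc of radius $\rho$ about $q$ in its leaf. The flow preserves volume, so it has periodic orbits and dense forward orbits. See \cite{FH19} for these facts. We also use Journ\'e's theorem \cite{Jou88}: a function is smooth if it is uniformly smooth along two transverse continuous foliations of complementary dimensions with uniformly smooth leaves.

Let $X^\perp\subset T^*\N$ be the annihilator of $X$. On sections of $\Lambda^pX^\perp$ the resolvent $(\mathcal L_X+\lambda)^{-1}$ continues meromorphically from $\operatorname{Re}\lambda\gg0$ to $\C$. As in \cite{KW20}, the range of its residue at $\lambda$ is the space $\Res_{\mathcal L_X,\Lambda^pX^\perp}(\lambda)$ of generalized resonant states.

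\subsection{Marked lengths and conjugacies}
Two closed negatively curved manifolds have the same marked length spectrum if an isomorphism of their fundamental groups, the \emph{marking}, preserves the lengths of closed geodesics. By a standard consequence of Gromov's orbit equivalence and Liv\v sic's theorem, the geodesic flows are then conjugate by a homeomorphism $\Phi:S\M_1\to S\M_2$; see \cite{Ham99,Kni02}. It lifts equivariantly to $S\widetilde\M_1\to S\widetilde\M_2$ and sends each oriented geodesic to the one with the corresponding endpoints at infinity.

The conjugacy $v\mapsto-\Phi(-v)$ acts on geodesics in the same way. By transitivity it equals $\varphi^2_\tau\circ\Phi$ for a constant $\tau$. Replacing $\Phi$ by $\varphi^2_{\tau/2}\circ\Phi$ we arrange
\begin{equation}\label{eq:flip}
\Phi(-v)=-\Phi(v).
\end{equation}

\section{Smoothness of conjugacies}\label{sec:smooth}
In this section $\Phi$ is as in Theorem \ref{thm:smooth}. It maps strong leaves to strong leaves. Given $a\in\N_1$ and a smooth germ $F:(W^u(a),a)\to(W^u(\Phi a),\Phi a)$, put
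\[
F_t:=\varphi^2_t\circ F\circ\varphi^1_{-t}.
\]
For large $t$ this map is defined on $W^u_\rho(\varphi^1_ta)$. We call $a$ a \emph{good point} if for some $F$ and some $\rho>0$
\begin{equation}\label{eq:good}
\sup_{W^u_\rho(\varphi^1_ta)}d(F_t,\Phi)\longrightarrow0\qquad(t\to\infty).
\end{equation}

\begin{prop}\label{prop:good}
For every periodic point $p$ the leaf $W^s(p)$ contains a good point.
\end{prop}

\subsection{Leaves and generating functions}
Let $T$ be a period of $p$. The following objects belong to the first flow. Primes denote their counterparts at $\Phi(p)$.

The two local strong leaves through $p$ project to transverse Lagrangians in the local space of orbits. Hence there are coordinates $(x,y,z)\in\R^n\times\R^n\times\R$ centered at $p$ with
\[
\alpha=dz+y\cdot dx,\qquad W^u_{\rm loc}(p)=\{y=0,\,z=0\},\qquad W^s_{\rm loc}(p)=\{x=0,\,z=0\}.
\]
The map $\varphi_T$ induces a symplectic germ $(x,y)\mapsto(\hat x,\hat y)$ preserving both axes. It has a generating function $A(y,\hat x)$, that is, $x=\partial_yA$ and $\hat y=\partial_{\hat x}A$, with $A(y,0)=A(0,\hat x)=0$. Its restriction to the stable axis is $f(y)=\partial_{\hat x}A(y,0)$. Replacing $T$ by a multiple, we may assume $\|Df\|\leq1/3$ on a small closed ball $\mathbb B$ about $0$.

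Choose small open discs $\mathcal A\subset W^s_{\rm loc}(p)$ and $\mathcal B\subset W^u_{\rm loc}(p)$ about $p$ with $\varphi_T\mathcal A\subset\mathcal A$ and $\varphi_{-T}\mathcal B\subset\mathcal B$. For $a\in\mathcal A$ and $b\in\mathcal B$ the Legendrian leaves have the form
\[
W^u_{\rm loc}(a)=\{y=\nabla U_a(x),\ z=-U_a(x)\},\qquad
W^s_{\rm loc}(b)=\{x=\nabla S_b(y),\ z=S_b(y)-x\cdot y\},
\]
where $S_b\in C^\infty(\mathbb B)$ and $U_a(0)=S_b(0)=0$. Note that $\nabla U_a(0)$ is the $y$-coordinate of $a$.

Let $U$ be any smooth germ with $U(0)=0$ and $\nabla U(0)\in\operatorname{int}\mathbb B$. For $S$ small in $C^2(\mathbb B)$ the function
\[
U(x)+S(y)-x\cdot y
\]
has a unique critical point $(x_*,y_*)$ near $(0,\nabla U(0))$, and it is nondegenerate. Denote the critical value by $\Delta(U,S)$. Then $\Delta(U,0)=0$, and the first variation is
\begin{equation}\label{eq:variation}
\dot\Delta=\dot U(x_*)+\dot S(y_*).
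\end{equation}
Suppose that $U$ depends smoothly on a parameter in a compact domain $\Theta$. By the implicit function theorem, $S\mapsto\Delta(U,S)$ is then a $C^l$ map from a neighborhood of zero in $C^{r+l+2}(\mathbb B)$ to $C^r(\Theta)$, for all $r,l$.

For $U=U_a$ and $S=S_b$ the critical point is the projection of the point $[a,b]\in W^u_{\rm loc}(a)$ whose local orbit meets $W^s_{\rm loc}(b)$. The critical value is the flow time from $[a,b]$ to that leaf. Therefore
\begin{equation}\label{eq:match}
\Phi[a,b]=[\Phi a,\Phi b],\qquad\Delta(U_a,S_b)=\Delta(U'_{\Phi a},S'_{\Phi b}).
\end{equation}
Put $b_k:=\varphi_{-kT}b$ and $S_k:=S_{b_k}$. Invariance of the stable foliation gives
\begin{equation}\label{eq:recursion}
S_{k+1}(y)=\Delta\big(A(y,\cdot),S_k\big),
\end{equation}
since both sides vanish at $0$ and have the same gradient. By hyperbolicity $S_k$ decays exponentially in $C^1$. It is bounded in every $C^r$, so interpolation gives one constant $c>0$ with $S_k=O(e^{-ck})$ in every $C^r(\mathbb B)$. Here and below all estimates are uniform in $b\in\mathcal B$.

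\subsection{Asymptotic expansions}
We say that a sequence $u_k$ of smooth functions, depending on $b$, has an \emph{expansion of order} $M$ if
\[
u_k=\sum_{(\nu,j)\in I}k^j\nu^k\,u_{\nu j}+O(e^{-Mk})\quad\text{in every }C^r.
\]
Here $I\subset\C\times\mathbb N_0$ is finite and independent of $b$, and the $u_{\nu j}$ are bounded in every $C^r$. We discard the terms with $k^j\nu^k=O(e^{-Mk})$. The remaining coefficients are then unique. In particular they vanish at any point where $u_k=O(e^{-Mk})$.

\begin{lem}\label{lem:expansion}
The sequence $S_k$ has expansions of every order. So does $\Delta(U,S_k)\in C^\infty(\Theta)$, for every smooth family $U$ as above.
\end{lem}
\begin{proof}
By Taylor's formula the second claim follows from the first. By \eqref{eq:variation} and \eqref{eq:recursion},
\[
S_{k+1}=LS_k+Q(S_k),\qquad LS:=S\circ f,
\]
where $Q$ vanishes to second order at zero. All derivatives of the iterates $f^k$ are $O(2^{-k})$. The chain rule then gives $\|L^k\|=O(2^{-rk})$ on the subspace of $C^r(\mathbb B)$ of functions whose derivatives of order less than $r$ vanish at $0$. This subspace is closed, invariant and of finite codimension. Hence $(1-\zeta L)^{-1}$ is meromorphic on $C^r(\mathbb B)$ for $|\zeta|<2^r$.

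The empty sum is an expansion of order $c$. Suppose that $S_k=e_k+O(e^{-Mk})$ is an expansion of order $M\geq c$. Each term of $e_k$ is $O(e^{-ck})$, and $Q(S_k)=Q(e_k)+O(e^{-(M+c)k})$. By Taylor's formula $Q(S_k)$ has an expansion of order $M+c$. For large $r$ it follows that
\[
\sum_kS_k\zeta^k=(1-\zeta L)^{-1}\Big(S_0+\zeta\sum_kQ(S_k)\zeta^k\Big)
\]
is meromorphic in $|\zeta|<e^{M+c}$ with values in $C^r(\mathbb B)$. The possible poles and the bounds on their orders are independent of $b$. In Cauchy's formula for $S_k$, move the contour to a pole-free circle of radius greater than $e^{M+c/2}$. The residues give an expansion of order $M+c/2$, which by uniqueness does not depend on $r$. Induction finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:good}}
Take $c$ valid for both flows. Fix $M$ such that $e^M$ exceeds the Lipschitz constant of $\varphi_T^2$, and an integer $m\geq M/c$. Let $\mathcal P$ be the space of real polynomials on $\R^n$ of degree at most $m$ without constant term. Let $P_a,P'_a\in\mathcal P$ be the Taylor polynomials of $U_a,U'_{\Phi a}$, and put
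\[
Z:=\{(P_a,P'_a):a\in\mathcal A\}\subset\mathcal P\times\mathcal P.
\]
For large $k$ the function $D_k(P,P'):=\Delta(P,S_k)-\Delta(P',S'_k)$ is defined on a fixed neighborhood of $\overline Z$. Here $S'_k=S'_{\Phi b_k}$. By Lemma \ref{lem:expansion}, $D_k$ has an expansion of order $M$ with smooth coefficients $D_{\nu j}$.

The critical point defining $\Delta(U_a,S_k)$ has $x_*=O(e^{-ck})$. Replacing $U_a$ by $P_a$ therefore changes this point and the critical value by $O(e^{-Mk})$. The same holds for the second flow. By \eqref{eq:match} we get $D_k=O(e^{-Mk})$ on $Z$. Hence every $D_{\nu j}$ vanishes on $Z$.

Among all smooth submanifolds of $\mathcal P\times\mathcal P$ containing a nonempty relatively open subset $Z_0$ of $Z$, choose one, $\mathcal Z$, of least dimension. If a smooth function vanishes on $Z$, then its differential vanishes on $T\mathcal Z$ at each point of $Z_0$. Otherwise its real or imaginary part would cut out a smaller submanifold. The map
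\[
\mathcal Z\to\R^n,\qquad(P,P')\mapsto\nabla P'(0),
\]
sends $Z_0$ onto a nonempty open set, because $\Phi$ restricts to a homeomorphism of local stable leaves. By Sard's theorem it is a submersion at some point $(P_a,P'_a)\in Z_0$. Choose tangent vectors $(\dot P_i,\dot P'_i)$ to $\mathcal Z$ at this point such that $\nabla\dot P'_1(0),\dots,\nabla\dot P'_n(0)$ are linearly independent. These choices do not depend on $b$.

The derivatives of $D_k$ along these vectors are $O(e^{-Mk})$. Let $x_k$, $x'_k$ be the $x$-coordinates of $[a,b_k]$ and $\Phi[a,b_k]$. Then \eqref{eq:variation} gives
\[
\dot P_i(x_k)=\dot P'_i(x'_k)+O(e^{-Mk}),\qquad i=1,\dots,n.
\]
The map $\dot P'=(\dot P'_1,\dots,\dot P'_n)$ is a local diffeomorphism fixing $0$. Use the $x$-coordinates as charts on the two unstable leaves and set $F:=(\dot P')^{-1}\circ\dot P$. We obtain
\[
d\big(F[a,b_k],\Phi[a,b_k]\big)=O(e^{-Mk}).
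\]
Finally, $\varphi_{kT}[a,b_k]=[\varphi_{kT}a,b]$. As $b$ runs through $\mathcal B$, these points cover $W^u_\rho(\varphi_{kT}a)$ for a fixed $\rho>0$. By the choice of $M$, \eqref{eq:good} holds along $t=kT$. After decreasing $\rho$ it holds for all real $t\to\infty$. \qed

\subsection{Proofs of Theorem \ref{thm:smooth} and Proposition \ref{prop:res}}
\begin{lem}\label{lem:apriori}
If $a$ is good, then for some $\rho>0$ the map $\Phi$ is smooth on $W^u_\rho(q)$ for all $q$ in the $\omega$-limit set of $a$. All its derivatives are bounded uniformly in $q$.
\end{lem}

We first deduce the two results. By Proposition \ref{prop:good} and the lemma, $\Phi$ is smooth on an unstable disc about a periodic point $p$. The points with dense forward orbit form a dense set which is a union of weak stable leaves, so this disc contains such a point $a$. It is good, with $F=\Phi$. A second application of the lemma shows that $\Phi$ is uniformly smooth along all strong unstable leaves, and hence along the weak ones. Reversing time gives the same for the strong stable leaves. By Journ\'e's theorem $\Phi$ is smooth, and by symmetry so is $\Phi^{-1}$. Since $d\Phi$ preserves the generators and the Anosov splittings, $\Phi^*\alpha_2=\alpha_1$. This proves Theorem \ref{thm:smooth}.

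For a geodesic flow the contact volume is a dimensional constant times the Riemannian volume. Moreover, $\Phi^*$ intertwines the resolvents on perpendicular forms and hence their residues. This proves Proposition \ref{prop:res}.

\begin{proof}[Proof of Lemma \ref{lem:apriori}]
Embed $\N_2$ in a Euclidean space and extend its flow to a smooth flow $\psi_s$ with $\|D\psi_s\|\leq e^{C_0s}$. Take $\rho$ small. Using the exponential map of the leaf at $\varphi^1_ta$, write $F_t$ as a vector-valued function $u_t$ on the ball $B_\rho\subset\R^n$. Then
\[
u_{t+s}=\psi_s\circ u_t\circ\chi_{t,s},\qquad\|D\chi_{t,s}\|\leq Ce^{-c_0s}.
\]
For fixed $s$ all derivatives of $\chi_{t,s}$ are bounded uniformly in $t$. Fix an integer $r>\max(1,C_0/c_0)$. Then fix $s$ so large that $C^re^{(C_0-rc_0)s}\leq1/4$ and $\chi_{t,s}(B_\rho)\subset B_{\rho/2}$. Put $M_t:=\sup_{B_\rho}|D^ru_t|$. The chain rule gives
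\[
M_{t+s}\leq\tfrac14M_t+C_{r,s}\sum\prod_i\sup_{B_{\rho/2}}|D^{j_i}u_t|,
\]
where the sum is over nonempty tuples with $1\leq j_i<r$ and $\sum j_i\leq r$.

Let $\eta<\min(1,\rho/2)$, and let $\delta\leq1$ bound the oscillation of $u_t$ on balls of radius $\eta$. The Landau-Kolmogorov inequality gives, on $B_{\rho/2}$,
\[
|D^ju_t|\leq C_r\,\delta^{1-j/r}(M_t+\eta^{-r})^{j/r}.
\]
Hence $M_{t+s}\leq\frac14M_t+C'_{r,s}\delta^{1/r}(M_t+\eta^{-r})$. By \eqref{eq:good} and the uniform continuity of $\Phi$, we can make $\delta$ as small as we wish for all large $t$ by fixing $\eta$ small. Then $M_{t+s}\leq\frac12M_t+\mathrm{const}$, so $M_t$ is bounded as $t\to\infty$. The lemma follows from \eqref{eq:good} and the Arzel\`a-Ascoli theorem.
\end{proof}

\section{Rigidity of pinched metrics}\label{sec:pinched}
Throughout this section $g_1,g_2$ are negatively curved and have the same marked length spectrum, $n\geq2$, and the curvature of $g_2$ satisfies $K\leq-1$. We fix a smooth conjugacy $\Phi$ satisfying \eqref{eq:flip}. For matrices, $\|\cdot\|$, $|\cdot|$ and $\|\cdot\|_1$ denote the operator, Hilbert-Schmidt and trace norms.

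\subsection{The images of the unit spheres}
For $x\in\widetilde\M_1$ and $v$ in the unit sphere $S_x\subset T_x\widetilde\M_1$ write $\Phi(v)=(y(v),w(v))$, with $y\in\widetilde\M_2$ and $w$ a unit vector at $y$. We call this map the \emph{front} of $x$. By \eqref{eq:flip}, $y$ is even and $w$ is odd in $v$. The front is Legendrian, so its derivatives along $S_x$ are maps
\[
J:=dy,\quad B:=Dw\ :\ v^\perp\to w^\perp,
\]
and $B^TJ$ is symmetric. Applying the flow gives the parallel fronts $p_t(v):=\exp_y(tw)$, with corresponding maps $J_t,B_t$.

Let $U_+$ and $-U_-$ be the unstable and stable solutions of the Riccati equation. Thus unstable and stable Jacobi fields satisfy $j'=U_+j$ and $j'=-U_-j$. The $U_\pm$ are symmetric and positive definite, and for $g_2$ comparison gives $U_\pm\geq1$.

\begin{lem}\label{lem:front}
The map $B_t$ is invertible, and $Y_t:=J_tB_t^{-1}$ is symmetric with $-U_-^{-1}<Y_t<U_+^{-1}$. For large $T$, the map $p_T$ embeds $S_x$ as the boundary of a strictly convex body, with shape operator $Y_T^{-1}>U_+$. Moreover $\cosh d(y(v),y(v'))\leq2$ for all $v,v'\in S_x$.
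\end{lem}
\begin{proof}
Identify $\ker\alpha$ with the normal Jacobi fields, with symplectic form $\omega(j,k)=\langle j',k\rangle-\langle j,k'\rangle$. Split $j=j^u+j^s$ and put
\[
\mathcal Q(j):=\omega(j^u,j^s)=\langle(U_++U_-)j^u,j^s\rangle.
\]
Call a Lagrangian subspace negative if $\mathcal Q$ is negative definite on it. These subspaces are the graphs of negative definite forms on $E^u$. They form a connected set and are transverse to $E^u$ and $E^s$. For either metric the vertical subspace $\{j(0)=0\}$ is negative. Since $d\Phi$ and the flows preserve $\mathcal Q$, so are the tangent spaces of all parallel fronts.

If $j'(0)=0$, then $U_+j^u=U_-j^s=:e$ at $0$, and $\mathcal Q(j)=\langle(U_+^{-1}+U_-^{-1})e,e\rangle\geq0$. So each negative Lagrangian has the form $\{j=Yj'\}$. The symmetric matrices $U_+^{-1}-Y$ and $U_-^{-1}+Y$ are invertible by transversality, and they are positive for $Y=0$. By connectedness they are always positive.

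As $t\to\infty$ the tangent spaces converge uniformly to $E^u$, so $Y_t>0$ for large $t$. A closed hypersurface of dimension at least two, immersed in a Hadamard manifold with positive second fundamental form, is embedded and bounds a convex body \cite{Ale77}. This gives the second claim.

A longest chord of $p_T(S_x)$ is normal at both ends $p_T(v),p_T(v')$. Thus $\Phi(v)$ and $\Phi(v')$ are tangent to the same geodesic, which forces $v'=-v$. So the diameter is $2T$. The point $y(v)$ is the midpoint of $p_T(v)$ and $p_T(-v)$. Comparison with the hyperbolic plane gives, for all $q$,
\[
2\cosh T\,\cosh d(q,y(v))\leq\cosh d(q,p_T(v))+\cosh d(q,p_T(-v)).
\]
Applying this twice yields $\cosh d(y(v),y(v'))\leq\cosh(2T)/\cosh^2T<2$.
\end{proof}

Put $Y:=Y_0$, so that $\|Y\|<1$, and
\[
G:=B^T(1-Y^2)B,\qquad\V:=\sqrt{\det G}=|\det B|\,\det(1-Y^2)^{1/2}.
\]
Let $\mu$ be the Liouville probability measure on $S\M_1$. Let $\E$ denote the mean over a fixed round sphere $S_x$.

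\begin{lem}\label{lem:riccati}
One has $\int\log\V\,d\mu\geq0$. If equality holds, then the eigenvalues of $Y$ are constant on $S\M_1$. If $Y\equiv0$, then the marking is induced by an isometry.
\end{lem}
\begin{proof}
Fix a geodesic of $g_1$, and parallel frames along it and its image. Let $j(s,t)$ be the Jacobi tensor in $t$ with $j(s,s)=0$ and $\partial_tj(s,s)=1$. Let $J(s,t)$ be its image under $d\Phi$. Put $B=\partial_tJ$ and $Y=JB^{-1}$; on the diagonal $s=t$ these are the maps above. We have $\partial_t^2J=\mathcal RJ$ with $\mathcal R:=-R(\cdot,w)w\geq1$, so $\partial_tY=1-Y\mathcal RY$. Since $d\Phi$ preserves Wronskians,
\[
B^T(\partial_sY)B=B^T\partial_sJ-J^T\partial_sB=(\partial_tj)^T\partial_sj-j^T\partial_s\partial_tj=-1.
\]
The derivative of $Y$ along the flow is therefore
\begin{equation}\label{eq:riccati}
\dot Y=1-Y\mathcal RY-(BB^T)^{-1}.
\end{equation}
The function $\tr\operatorname{artanh}Y$ on $S\M_1$ has flow derivative $\tr[(1-Y^2)^{-1}\dot Y]$, whose integral is zero. Hence
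\[
n-\int\tr G^{-1}d\mu=\int\tr\big[(1-Y^2)^{-1}Y(\mathcal R-1)Y\big]d\mu\geq0.
\]
Also $\log\det G\geq n-\tr G^{-1}$, with equality only for $G=1$. This proves the inequality. Equality forces $G=1$ and $Y\mathcal RY=Y^2$, so $\dot Y=0$ by \eqref{eq:riccati}. By transitivity the eigenvalues are then constant.

If $Y\equiv0$, then $y$ depends only on $x$. The map $x\mapsto y$ is smooth, equivariant, and preserves unit speed geodesics. It is thus a local isometry of the universal covers, and hence an isometry.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} in dimension three}
Let $n=2$ and fix $x$. The following inequality needs no pinching.

\begin{lem}\label{lem:area}
The signed area of the front is nonpositive: $\E\big(|\det B|\det Y\big)\leq0$.
\end{lem}

We show first that it implies the theorem. Put $a_\pm:=\E\big(|\det B|\max(\pm\det Y,0)\big)$, so that $a_+\leq a_-$. The plane bundle $w^\perp$ over $S_x$ is isomorphic to $TS_x$ by $B$. By the Gauss equation its induced connection has curvature $(1+K(w^\perp)\det Y)|\det B|$ times the area form of $S_x$. The Gauss-Bonnet formula and $-3\leq K\leq-1$ give
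\[
\E|\det B|=1-\E\big(K(w^\perp)|\det B|\det Y\big)\leq1+3a_+-a_-.
\]
Furthermore $\det(1-Y^2)^{1/2}\leq1-|\det Y|$, with equality only if the two eigenvalues of $Y$ have the same modulus. Thus
\[
\E\V\leq\E|\det B|-a_+-a_-\leq1+2(a_+-a_-)\leq1.
\]
By Jensen's inequality and Lemma \ref{lem:riccati}, equality holds throughout for every $x$, and the eigenvalues of $Y$ are constant. Now $a_+=a_-$ gives $\det Y=0$. As the eigenvalues have the same modulus, $Y\equiv0$. This proves case (1).

\begin{proof}[Proof of Lemma \ref{lem:area}]
For a unit speed geodesic $c:\R\to\widetilde\M_2$ transverse to the map $y$, put
\[
\nu(c):=\sum_{v:\ y(v)\in c}\sgn\det Y(v).
\]
Almost every geodesic is transverse. Send $(v,e)$ to the geodesic through $y(v)$ with direction $e$. This map pulls back the Liouville measure on geodesics to $|\langle e,w\rangle|\,|\det J|\,dv\,de$. Hence the signed area is a positive constant times $\int\nu(c)\,dc$, and it suffices to prove $\nu(c)\leq0$.

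The map $y$ descends to $\R P^2$, and there it meets the properly embedded line $c\subset\widetilde\M_2\cong\R^3$ an even number of times. Since $\det Y(-v)=\det Y(v)$, the number $\nu(c)$ is divisible by $4$. So we only need to show $\nu(c)\leq2$.

We may assume that $c$ meets the front. Take $T$ large. The front consists of midpoints of chords, so it lies in the interior of the convex bodies bounded by $p_T$ and $p_{2T}$. Thus $c$ crosses each of these surfaces exactly twice, transversally. Consider
\[
f(s,v):=d\big(c(s),p_T(v)\big),\qquad\Omega:=\{f\leq T\}\subset\R\times S_x.
\]
Where $f>0$, one has $d_vf=0$ exactly when $c(s)=p_t(v)$ for some $t$, and then $f=|T-t|$. On the level $f=T$ this means $t=0$ or $t=2T$. At such points $\partial_sf\neq0$ by transversality. So $\Omega$ is a compact $3$-manifold with smooth boundary, and these points are the critical points of $s$ on $\partial\Omega$. The sign of the Hessian determinant of $s|_{\partial\Omega}$ is that of $\det d^2_vf$.

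At the two points with $t=2T$ the form $d_v^2f$ is positive definite. At a point with $t=0$, let $\mathcal A$, $\mathcal J$ be the Jacobi tensors along $t\mapsto p_t(v)$ with initial values and derivatives $(0,1)$ and $(Y,1)$. On the tangent plane of $p_T$ the form $d^2_vf$ is the difference of shape operators
\[
(\mathcal A'\mathcal A^{-1}-\mathcal J'\mathcal J^{-1})(T)=\big(\mathcal A(T)^{-1}\big)^T\,Y\,\mathcal J(T)^{-1},
\]
by constancy of the Wronskian. Here $\det\mathcal A(T)>0$. Also $\det\mathcal J(T)=\det Y_T\det\mathcal J'(T)>0$, as $\mathcal J'$ is never singular. So the sign is that of $\det Y$, and Morse theory gives
\begin{equation}\label{eq:euler}
\nu(c)+2=\chi(\partial\Omega)=2\chi(\Omega).
\end{equation}

We claim that the two zeros of $f$ are its only local minima. At any other critical point, $c$ meets a normal geodesic orthogonally at $c(s)=p_t(v)$ with $t\neq T$. If $t>T$, the distance to the body bounded by $p_T$ has a critical point with positive value along $c$. This is impossible, since that distance is convex and $c$ meets the body. If $t<T$, let $j$ be the unstable Jacobi field with $j(t)=c'(s)$. Vary the endpoints along $c$ and $p_T(S_x)$ in the directions $j(t)$ and $j(T)$. The second variation of $f$ is
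\[
\big\langle(U_+-Y_T^{-1})j,j\big\rangle(T)-\langle U_+j,j\rangle(t),
\]
which is negative by Lemma \ref{lem:front}. The claim follows.

Each component of $\Omega$ contains a local minimum, so there are at most two components. Since $f$ is convex in $s$, moving $s$ to the foot point of $p_T(v)$ on $c$ retracts $\Omega$ onto a copy of $\{v:d(p_T(v),c)\leq T\}$. This is a compact subsurface of the two-sphere with at most two components. Hence $\chi(\Omega)\leq2$, and \eqref{eq:euler} gives $\nu(c)\leq2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} in arbitrary dimension}
Assume $-1-\eps\leq K\leq-1$, with $\eps$ below a small absolute constant. From now on $C,c>0$ denote absolute constants, and $O(b)$ denotes a linear map of operator norm at most $Cb$.

Fix $x$, and let $z\in\widetilde\M_2$ minimize $\E\log\cosh(d(z,y)/2)$. The point $z$ lies in every closed ball containing the front, since projection to such a ball decreases the distances to the front. So $r:=d(z,y)$ satisfies $\cosh r\leq2$ by Lemma \ref{lem:front}. In $T_z\widetilde\M_2=\R^{n+1}$ define
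\[
\bar y:=\frac{\tanh(r/2)}{r}\exp_z^{-1}y,\qquad N:=\text{the parallel transport of $w$ to $z$},\qquad h:=\langle\bar y,N\rangle.
\]
Then $\bar y$ is even, $N$ is odd, $|\bar y|^2\leq1/3$ and $r\leq C|\bar y|$. Minimality of $z$ gives $\E\bar y=0$.

Trivialize $T\widetilde\M_2$ by radial parallel transport. Let $\theta$ and $\varpi$ be the solder and connection forms, so that along the front $\theta=YB$ and $dN+\varpi N=B$. In constant curvature $-1$, the map $\bar y$ is the coordinate of the Poincar\'e ball, and these forms are
\[
\theta_0=\frac{2\,d\bar y}{1-|\bar y|^2},\qquad\varpi_0N=h\,\theta_0-\langle\theta_0,N\rangle\bar y.
\]
In general, put $\xi=\exp_z^{-1}y$. Then $\theta=j(1)$ and $\varpi=\int_0^1R(\xi,j(s))\,ds$, where $j$ is the Jacobi field along $\exp_z(s\xi)$ with $j(0)=0$, $j'(0)=d\xi$. By polarization, $R$ differs from the hyperbolic curvature tensor by at most $C\eps$ as a multilinear map. Gronwall's inequality shows that $\theta-\theta_0$ and $\varpi-\varpi_0$ have norm at most $C\eps|\bar y|$ on unit vectors. Therefore
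\begin{gather}
\theta_0=\big(1+O(\eps|\bar y|)\big)YB,\qquad dN+\varpi_0N=\big(1+O(\eps|\bar y|)Y\big)B,\label{eq:cartan}\\
dN=\big(1-hY+O(\eps|\bar y|)Y\big)B.\label{eq:gauss}
\end{gather}
In particular $N:S_x\to S^n$ is a local diffeomorphism, and hence a diffeomorphism.

We need two lemmas, which are proved in the next subsections. De Sitter space is the set of unit spacelike vectors in $\R^{n+1,1}$.

\begin{lem}\label{lem:desitter}
An odd spacelike immersion of $S^n$ into de Sitter space has volume at most $|S^n|$.
\end{lem}

\begin{lem}\label{lem:poincare}
One has $\E\log|\det B|+c\,n\,\E|\bar y|^2\leq C\,\E|Y|^2$.
\end{lem}

The pair $(\bar y,N)$ defines a unit tangent vector of the Poincar\'e ball. In the hyperboloid model this vector is a point $\hat w(v)$ of de Sitter space, and $\hat w$ is odd. By \eqref{eq:cartan} the metric induced by $\hat w$ is
\[
|dN+\varpi_0N|^2-\langle\theta_0,N\rangle^2=B^T(1+\mathcal E)B,\qquad\|\mathcal E\|\leq C\eps,\quad\|\mathcal E\|_1\leq C\eps|\bar y|\,\|Y\|_1.
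\]
So $\hat w$ is spacelike, with volume density at least $|\det B|\exp(-C\eps|\bar y|\|Y\|_1)$. Lemma \ref{lem:desitter}, Jensen's inequality and $\|Y\|_1\leq\sqrt n\,|Y|$ give
\[
\E\log|\det B|\leq C\eps\,\E\big(n|\bar y|^2+|Y|^2\big).
\]
Adding $C\eps/c$ times the inequality of Lemma \ref{lem:poincare} eliminates $\bar y$. We get $\E\log|\det B|\leq C_1\eps\,\E|Y|^2$ with $C_1$ absolute. Since $\log\det(1-Y^2)\leq-|Y|^2$, integration over $x$ and Lemma \ref{lem:riccati} yield
\[
0\leq\int\log\V\,d\mu\leq\big(C_1\eps-\tfrac12\big)\int|Y|^2d\mu.
\]
For $\eps<1/(2C_1)$ this forces $Y\equiv0$, which proves case (2). \qed

\subsection{Proof of Lemma \ref{lem:desitter}}
De Sitter space is $\R\times S^n$ with timelike first factor. The projection of the immersion to $S^n$ is a local diffeomorphism, hence a diffeomorphism. So the image is $\{(e,f(e))/\sqrt{1-f(e)^2}:e\in S^n\}$ for an odd function $f$. It is spacelike exactly when $f^2+|\nabla f|^2<1$, and its volume is
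\[
\int_{S^n}(1-f^2)^{-n/2}\sqrt{1-\sigma^2},\qquad\sigma:=|\nabla f|/\sqrt{1-f^2}.
\]
Fix $\ell<1$ with $f^2+|\nabla f|^2<\ell^2$. Restrict $f$ to a great circle with angle parameter $\vartheta$. For every $a\in\R^2$, the function $f-a_1\cos\vartheta-a_2\sin\vartheta$ changes sign under $\vartheta\mapsto\vartheta+\pi$, so it has at least two zeros. Thus the map
\[
(\vartheta,s)\mapsto a=f(\vartheta)(\cos\vartheta,\sin\vartheta)+s(-\sin\vartheta,\cos\vartheta)
\]
takes each value at least twice. Its Jacobian is $|f'-s|$. Integrating $(1-|a|^2)^{-(n+2)/2}$ over $|a|<\ell$ gives
\begin{equation}\label{eq:crofton}
\frac1{2\pi}\int_0^{2\pi}\!\!\int_{s^2<\ell^2-f^2}\frac{|f'-s|\,ds\,d\vartheta}{(1-f^2-s^2)^{(n+2)/2}}\geq\frac2n\big[(1-\ell^2)^{-n/2}-1\big].
\end{equation}
Define $\psi$ by $\psi''(s)=2(1-s^2)^{-(n+2)/2}$ and $\psi(0)=\psi'(0)=0$. The inner integral equals
\[
\frac2n(1-\ell^2)^{-n/2}+(1-f^2)^{-n/2}\Big[\psi\big(f'/\sqrt{1-f^2}\big)-\frac2n\Big].
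\]
Indeed, both expressions are even in $f'$, agree at $f'=0$, and have the same second derivative in $f'$. If $u$ is uniform on $S^{n-1}$, the mean of $u_1^{2k+2}$ is $(\frac12)_{k+1}/(\frac n2)_{k+1}$, in terms of rising factorials. Expanding $\psi$ in its power series, we find that the mean of $\psi(\sigma u_1)$ is
\[
\frac2n\sum_{k\geq0}\frac{(\frac12)_k}{2\,(k+1)!}\,\sigma^{2k+2}=\frac2n\big(1-\sqrt{1-\sigma^2}\big).
\]
Averaging \eqref{eq:crofton} over all great circles now shows that $(1-f^2)^{-n/2}\sqrt{1-\sigma^2}$ has mean at most $1$. \qed

\subsection{Proof of Lemma \ref{lem:poincare}}
Put $d=n+1$ and write $\mathcal H$ for differential entropy. Fathi \cite{Fat18} proved that
\[
W_2(\mu_+,\mu_-)^2\leq2\operatorname{Ent}_\gamma(\mu_+)+2\operatorname{Ent}_\gamma(\mu_-)
\]
for probability measures on $\R^d$ of which one is centered. Here $W_2$ is the Wasserstein distance and $\operatorname{Ent}_\gamma$ is the entropy relative to the standard Gaussian. For centered random vectors $\Xi_\pm$ with finite entropy and variance, expanding the squares turns this into
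\begin{equation}\label{eq:fathi}
\mathcal H(\Xi_+)+\mathcal H(\Xi_-)\leq d\log(2\pi)+\sup\E\langle\Xi_+,\Xi_-\rangle,
\end{equation}
where the supremum is over all couplings.

Regard $\bar y$ and $h$ as functions of $N\in S^n$, and let $Z:N^\perp\to\R^d$ be the differential of $\bar y$. By \eqref{eq:cartan} and \eqref{eq:gauss},
\[
\|Z\|\leq C,\qquad|Z|\leq C|Y|,\qquad|Z^TN|\leq C\eps|\bar y|,
\]
and we have $\nabla h=\bar y-hN+Z^TN$. For $\rho\geq0$ define
\[
V(\rho N):=\rho(\bar y+hN),\qquad\phi(\rho N):=\rho^2h.
\]
Then $V$ is $\Lambda$-Lipschitz on $\R^d$ with $\Lambda$ absolute. Also $\nabla\phi-V=\rho Z^TN$, so $|\nabla\phi-V|\leq\eps'|V|$ with $\eps'=C\eps\leq1$.

Let $\Xi:=\rho N(v)$, where $v$ is uniform on $S_x$ and $\rho$ is the norm of an independent standard Gaussian vector. Then
\[
\E\Xi=0,\qquad\E|\Xi|^2=d,\qquad\mathcal H(\Xi)=\tfrac d2\log(2\pi e)+\E\log|\det dN|.
\]
Write $V=V(\Xi)$, $m:=\E V$, $\Var V:=\E|V-m|^2$ and $a^2:=|\bar y|^2-h^2$. We have $\E|V|^2=d\,\E(a^2+4h^2)$ and $|m|^2\leq d\,\E h^2$. Hence
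\begin{equation}\label{eq:variance}
\Var V\geq d\,\E(a^2+3h^2)\geq\max\big(d\,\E|\bar y|^2,\ \tfrac34\E|V|^2\big).
\end{equation}
Up to an error of Hilbert-Schmidt norm $C|Y|$, the differential $DV$ sends $N$ to $\bar y+hN$, and sends $e\perp N$ to $he+\langle\bar y,e\rangle N$. The squared norm of this main part is $2a^2+(n+4)h^2$, which is at most $\frac23d(a^2+3h^2)$ because $n\geq2$. Thus
\begin{equation}\label{eq:energy}
\E|DV|^2\leq\tfrac34\Var V+C\,\E|Y|^2.
\end{equation}

We apply \eqref{eq:fathi} to $\Xi_\pm:=\Xi\pm t(V-m)$ with $t:=1/(10\Lambda)$. These vectors are bi-Lipschitz images of $\Xi$. Using $|\tr(DV)^{2k}|\leq\Lambda^{2k-2}|DV|^2$, we get
\begin{equation}\label{eq:entropy}
\mathcal H(\Xi_+)+\mathcal H(\Xi_-)=2\mathcal H(\Xi)+\E\log\det\big(1-t^2(DV)^2\big)\geq2\mathcal H(\Xi)-\tfrac{100}{99}t^2\,\E|DV|^2.
\end{equation}
Every coupling of $\Xi_+$ and $\Xi_-$ comes from a coupling $(\Xi,\Xi')$ of two copies of $\Xi$. Put $V':=V(\Xi')$ and $\delta:=|\Xi-\Xi'|$. Equality of the marginals gives
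\[
\E\langle\Xi_+,\Xi_-\rangle=d-t^2\Var V+\E\Big[-\tfrac12\delta^2+t\langle V+V',\Xi'-\Xi\rangle+\tfrac{t^2}2|V-V'|^2\Big].
\]
Integrating $\nabla\phi$ along the segment from $\Xi$ to $\Xi'$ shows that
\[
\langle V+V',\Xi'-\Xi\rangle\leq2\big(\phi(\Xi')-\phi(\Xi)\big)+3\Lambda\delta^2+2\eps'|V|\delta.
\]
The first term on the right has mean zero. So the mean of the square bracket is at most
\[
\E\big(-\tfrac16\delta^2+2t\eps'|V|\delta\big)\leq6t^2\eps'^2\,\E|V|^2.
\]
Together with \eqref{eq:fathi} and \eqref{eq:entropy} this gives
\[
2\,\E\log|\det dN|+t^2\Var V\leq\tfrac{100}{99}t^2\,\E|DV|^2+6t^2\eps'^2\,\E|V|^2.
\]
For small $\eps$, \eqref{eq:variance} and \eqref{eq:energy} now yield
\[
2\,\E\log|\det dN|+\tfrac15t^2d\,\E|\bar y|^2\leq C\,\E|Y|^2.
\]
Finally, \eqref{eq:gauss} implies
\[
\log|\det B|-\log|\det dN|\leq C|\bar y|\,\|Y\|_1\leq\tfrac1{20}t^2n|\bar y|^2+C|Y|^2.
\]
The last two inequalities prove the lemma with $c=t^2/20$. This completes the proof of Theorem \ref{thm:main}. \qed

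\end{document}
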